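\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{typearea}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem*{corollary*}{Corollary}

\newcommand{\IC}{{\bf C}}
\newcommand{\IR}{{\bf R}}
\newcommand{\IZ}{{\bf Z}}
\newcommand{\IQ}{{\bf Q}}
\newcommand{\IQbar}{\overline{\bf Q}}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\Gal}{{\rm Gal}}

\begin{document}

\title{Singular Moduli and Prescribed Frobenius Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider an elliptic curve without complex multiplication whose
$j$-invariant generates a number field with an imaginary quadratic
subfield. We prove that every imaginary quadratic field is the
Frobenius field of infinitely many of its reductions. This yields the
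qualitative form of the Lang--Trotter Conjecture on Frobenius fields
for curves over $\IQ$ with full rational $2$-torsion. The proof
produces prime divisors of degree one in the difference between a
singular modulus and a fixed algebraic number.
\end{abstract}
\maketitle

\section{Introduction}

Let $K\subset\IC$ be an imaginary quadratic field and let
$\cO_f=\IZ+f\cO_K$ be its order of conductor $f$. We write $\cJ_f$ for
the set of $j$-invariants of complex elliptic curves with endomorphism
ring $\cO_f$, and we say that they have conductor $f$. These singular
moduli are algebraic integers and form a single Galois orbit over
$\IQ$. By Deuring's Theorem the corresponding curves have ordinary
reduction above a prime $p$ that splits in $K$, and the endomorphism
ring remains $\cO_f$ if in addition $p\nmid f$. Above all other primes
the reduction is supersingular. This material can be found in the
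books of Cox \cite{Cox} and Lang \cite{Lang}.

Answering a question of Masser, Habegger \cite{Habegger} showed that
only finitely many singular moduli are units. More generally, if
$\alpha$ is algebraic, then by his Theorem 2 the difference $\alpha-x$
has a prime divisor for all but finitely many singular moduli $x$. For
$\alpha=0$ this was sharpened by Bilu, Habegger, and K\"uhne
\cite{BHK} and by Herrero, Menares, and Rivera-Letelier \cite{HMR}. If
$\alpha=j(E)$ and $x\in\cJ_f$, then the reduction of $E$ acquires
multiplication by $K$ at such a prime divisor. It could happen,
however, that all these reductions are supersingular.

The ordinary ones are the subject of a conjecture from 1976. Let $E$
be an elliptic curve over a number field $F$, without complex
multiplication over $\IQbar$. At a prime of good ordinary reduction,
the Frobenius endomorphism generates the endomorphism algebra of the
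reduced curve. This algebra is called the Frobenius field. Let
$\pi_{E,K}(X)$ count the ordinary primes of norm at most $X$ with
Frobenius field $K$. For $F=\IQ$, Lang and Trotter \cite{LT} predict
that
\begin{equation*}
\pi_{E,K}(X)\sim C_{E,K}\frac{X^{1/2}}{\log X}
\quad\text{with}\quad C_{E,K}>0
\end{equation*}
for every $K$. Over any number field one expects every $K$ to occur
infinitely often, see \cite{Charles}. We prove this for the following
class of curves.

\begin{theorem}
\label{thm:LT}
Let $E$ be an elliptic curve over a number field, without complex
multiplication. Suppose that $\IQ(j(E'))$ contains an imaginary
quadratic field for some curve $E'$ that is isogenous to $E$ over
$\IQbar$. Then for every imaginary quadratic field $K$ there is $c>0$
such that
\begin{equation}
\label{eq:LT}
\pi_{E,K}(X)\ge c\,\frac{\log X}{\log\log X}
\end{equation}
for all large $X$.
\end{theorem}

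The field $K$ is unrelated to the field in the hypothesis. For
example, the theorem covers all $K$ and all curves over an imaginary
quadratic field whose $j$-invariant is not rational. Since it allows
an isogeny, it also applies in Lang and Trotter's original setting.

\begin{corollary*}
Let $E$ be an elliptic curve over $\IQ$ without complex
multiplication. Suppose that all its points of order $2$ are rational,
or that one of them is rational and the discriminant of $E$ is
negative. Then (\ref{eq:LT}) holds for every imaginary quadratic field
$K$.
\end{corollary*}

Upper bounds for $\pi_{E,K}$ have been studied extensively, see
Cojocaru, Fouvry, and Murty \cite{CFM} and Zywina \cite{Zywina}. In
the other direction, we know of no pair $(E,K)$ in the literature for
which $\pi_{E,K}$ is shown to be unbounded. The analogous statement
for supersingular primes is Elkies's Theorem \cite{Elkies1,Elkies2},
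which holds over fields with a real place. Charles
\cite[Corollary 1.2]{Charles} proved that $E$ has infinitely many
supersingular primes or else every $K$ occurs infinitely often. Wang
\cite{Wang} obtained a quantitative alternative of this kind for
certain curves over $\IQ$, and \cite{LB} gives a lower bound for the
number of primes at which the geometric endomorphism algebra contains
$K$. None of these results separates the ordinary primes from the
supersingular ones.

We separate them by means of a theorem that needs no hypothesis on the
field $\IQ(\alpha)$. We say that a prime of a number field has degree
one if the completion there is $\IQ_p$.

\begin{theorem}
\label{thm:degone}
Let $\alpha$ be an algebraic number that is not a singular modulus and
let $K$ be an imaginary quadratic field. All positive integers $f$
outside a set of density zero have the following property. For every
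$x\in\cJ_f$, the difference $\alpha-x$ has positive valuation at some
prime of $\IQ(\alpha,x)$ of degree one and of residue characteristic
$p>f$.
\end{theorem}

If such a prime is supersingular, then genus theory forces $-p$ to be
a square modulo $f$. This leads to the next result, which implies
Theorem \ref{thm:LT}.

\begin{theorem}
\label{thm:orders}
Let $E$ be an elliptic curve without complex multiplication, defined
over the number field $F=\IQ(j(E))$, and let $m\ge 1$. Suppose that
$E$ has only finitely many supersingular primes of degree one whose
residue characteristic $p$ is such that $-p$ is a square modulo $m$.
Let $K$ be any imaginary quadratic field. Then for all multiples $f$
of $m$ outside a set of density zero, there is a prime of $F$ of
degree one at which $E$ has good ordinary reduction with endomorphism
ring $\cO_f$. Moreover, (\ref{eq:LT}) holds.
\end{theorem}

The hypothesis can be verified by congruences because it involves only
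primes of degree one. For instance, it holds with $m=1$ if
$E[n]\subset E(F)$ for some $n\ge 3$, as the traces of Frobenius are
then congruent to $2$ modulo $n$. Our method does not treat an
arbitrary curve over $\IQ$, and (\ref{eq:LT}) is far below the
conjectured growth.

The proof of Theorem \ref{thm:degone} starts from Habegger's argument.
It shows that the prime divisors of all $\alpha-x$ with $x$ of
conductor at most $Y$ have total logarithmic size at least a multiple
of $Y^2\log Y$. Congruences in which $\alpha$ is just as close to a
second singular modulus contribute $o(Y^2\log Y)$. To see this we
count lattice points in groups of homomorphisms and average over the
degree, as was done by Charles \cite{Charles} and by Shankar, Shankar,
Tang, and Tayou \cite{SSTT}. We also use the principle, familiar from
Gross and Zagier \cite{GZ} and Kaneko \cite{Kaneko}, that
endomorphisms of small degree commute.

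The main new step concerns the remaining primes of higher degree.
There the decomposition group turns $\alpha\equiv x$ into a second
congruence $\alpha'\equiv x'$. The conjugates $x$ and $x'$ are linked
by an isogeny of some degree $n=O(Y)$, so the prime divides
$\Phi_n(\alpha,\alpha')$, where $\Phi_n$ is the modular polynomial.
Summing over all such $n$ would only give the useless bound
$O(Y^2\log Y)$. But $n$ is the norm of an ideal of $\cO_K$, and these
norms have density zero. The outcome is an averaged bound for greatest
common divisors of the kind studied by Campagna and Dill \cite{CD}.
The argument fails if $\alpha$ and $\alpha'$ belong to isogenous
curves, as they do in the corollary. We exclude this case with a level
structure.

\section{Congruences with Singular Moduli}
\label{sec:congruences}

Until the end of Section \ref{sec:degone} we fix $K$ and $\alpha$ as
in Theorem \ref{thm:degone}. The positive constants $c_1,c_2,\ldots$
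and all implied constants may depend on both. Let $d$ be the
discriminant of $K$ and let $A$ be the set of conjugates of $\alpha$
over $\IQ$. For $a\in\IQbar$ we write $E_a$ for an elliptic curve with
$j$-invariant $a$. We call $a$ and $b$ isogenous if $E_a$ and $E_b$
are isogenous over $\IQbar$.

We put $h_f=\#\cJ_f$ and $\psi(n)=n\prod_{p\mid n}(1+1/p)$, so that
$\psi(n)=O(n\log\log 3n)$. The class number formula for orders gives
\begin{equation}
\label{eq:hf}
\varphi(f)/3\le h_f\le h_1\psi(f).
\end{equation}

For each prime $p$ we fix an embedding $\IQbar\subset\IC_p$. Let $v_p$
be the resulting valuation, with $v_p(p)=1$, and let
$D_p\subset\Gal(\IQbar/\IQ)$ be its decomposition group. The absolute
logarithmic Weil height is denoted by $h$.

The polynomial $\Phi_n\in\IZ[U,V]$ vanishes at $(a,b)$ if and only if
there is a cyclic isogeny $E_a\rightarrow E_b$ of degree $n$. It has
degree $\psi(n)$ in each variable, and Cohen \cite{Cohen} showed that
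its logarithmic height is $O(\psi(n)\log 2n)$. Any algebraic
$z\not=0$ satisfies
$\sum_p\max\{0,v_p(z)\}\log p\le[\IQ(z):\IQ]h(z)$. Therefore,
\begin{equation}
\label{eq:Phi}
\sum_p \max\{0,v_p(\Phi_n(a,b))\}\log p\le c_1\psi(n)\log 2n
\end{equation}
for all $n\ge 1$ and all $a,b\in A\cup\cJ_1$ that are not isogenous.

We collect some classical facts on isogenies. If $x\in\cJ_f$, we call
a subgroup of $E_x$ of prime order $\ell$ descending if the quotient
has conductor $\ell f$.

\begin{lemma}
\label{lem:isogenies}
Let $x\in\cJ_f$.
\begin{enumerate}
\item[(i)] There is $x_1\in\cJ_1$ with $\Phi_f(x_1,x)=0$.
\item[(ii)] If $x'\in\cJ_f$, then $\Phi_n(x,x')=0$ for some
$n\le |d|^{1/2}f$ that is the norm of an ideal of $\cO_K$.
\item[(iii)] The curve $E_x$ has a descending subgroup of each prime
order. If $C\subset E_x$ is cyclic of order $n$ and all its subgroups
of prime order are descending, then $E_x/C$ has conductor $nf$.
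\end{enumerate}
\end{lemma}
\begin{proof}
We write $E_x=\IC/\Lambda$ with $\Lambda$ an invertible $\cO_f$-ideal.
Then $\cO_K\Lambda/\Lambda\cong\cO_K/\cO_f$ is cyclic of order $f$,
which gives (i).

By reduction theory, each class in the Picard group of $\cO_f$
contains an ideal $\mathfrak a$ such that $\cO_f/\mathfrak a$ is
cyclic of order $n\le|d|^{1/2}f$. As $\mathfrak a$ is locally
principal, $\mathfrak a\cO_K$ has norm $n$ too. For a suitable class
we have $E_{x'}\cong\IC/\mathfrak a^{-1}\Lambda$, and (ii) follows.

The power of $\ell$ in the conductor depends only on
$\Lambda\otimes\IZ_\ell$. So in (iii) we may suppose that $n$ is a
power of $\ell$. A lattice containing $\Lambda$ with index $\ell$ is
stable under $\cO_{\ell f}=\IZ+\ell\cO_f$. It defines a descending
subgroup unless it is stable under $\cO_f$. The exceptions correspond
to the ideals of order $\ell$ in $\cO_f/\ell\cO_f$. Thus there are at
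most two exceptions among the $\ell+1$ subgroups, and exactly one if
$\ell\mid f$. After a descending step, the exception must be the
kernel of the dual isogeny. A cyclic isogeny never returns along the
dual, so all its further steps descend.
\end{proof}

We measure congruences by isomorphisms. Let $W\subset\IC_p$ be the
ring of integers in a finite extension of the completed maximal
unramified extension of $\IQ_p$. We always take $W$ so large that the
finitely many curves with integral $j$-invariant under discussion are
elliptic curves over $W$, and that all homomorphisms between them are
defined over $W$. For $t>0$ we set
$W_t=W/\{z\in W;\,\, v_p(z)\ge t\}$.

Let $a\in A$ and let $x$ be a singular modulus. We define $t_p(a,x)$
as the largest $t>0$ such that $E_a$ and $E_x$ are isomorphic over
$W_t$. We set $t_p(a,x)=0$ if there is no such $t$ or if $v_p(a)<0$.
The scheme of isomorphisms is finite and unramified over $W$, so
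enlarging $W$ does not change this value.

Suppose $v_p(a)\ge0$ and let $\varpi$ be a uniformizer of $W$. By
Gross and Zagier's Proposition 2.3 \cite{GZ}, the quotient
$v_p(a-x)/v_p(\varpi)$ is half the sum over $k\ge1$ of the number of
isomorphisms $E_a\rightarrow E_x$ modulo $\varpi^k$. An elliptic curve
has at most $24$ automorphisms, and only $\pm1$ if its $j$-invariant
is neither $0$ nor $1728$. Hence for all $a\in A$
\begin{equation}
\label{eq:GZ}
t_p(a,x)\le\max\{0,v_p(a-x)\}\le 12\,t_p(a,x),
\end{equation}
with equality on the left if $v_p(a)=v_p(a-1728)=0$.

\begin{lemma}
\label{lem:lift}
Let $x\in\cJ_f$ and $x'\in\cJ_{f'}$, and let
$\theta:E_x\rightarrow E_{x'}$ be an isomorphism over $W_t$. Suppose
that $m\theta$ lifts to $W$ for some integer $m\ge1$. If $p\nmid ff'$
or if $t>1/(p-1)$, then $x=x'$.
\end{lemma}
\begin{proof}
It is enough to lift $\theta$, since a lift has degree $1$.

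Say $t>1/(p-1)$. Then the kernel of $W\rightarrow W_t$ has
topologically nilpotent divided powers. By Grothendieck--Messing
theory, Chapter V \cite{Messing}, and Grothendieck's Existence
Theorem, a homomorphism over $W_t$ induces a map between the de Rham
cohomology groups over $W$, and it lifts if and only if this map
respects the Hodge filtrations. The filtrations are direct summands.
So if $m\theta$ respects them, then $\theta$ does too.

Now say $p\nmid ff'$. After localizing at $p$, the lattices of both
curves are fractional ideals of the principal ideal domain
$\cO_K\otimes\IZ_{(p)}$. So there is an isogeny
$\eta:E_{x'}\rightarrow E_x$ of degree prime to $p$. The endomorphism
$\eta\theta$ lies in $m^{-1}\cO_f$ and is integral over $\IZ$, so it
lies in $\cO_K$. Thus $f\eta\theta$ lifts, and so does
$f(\deg\eta)\theta$. We may therefore assume $p\nmid m$. Reduction is
then injective on $m$-torsion points. So the lift of $m\theta$ kills
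$E_x[m]$ and is divisible by $m$.
\end{proof}

Let $Y$ be a large parameter and put
$\cJ(Y)=\bigcup_{f\le Y}\cJ_f$. Let $\cS$ be the set of primes $p$
such that some $a\in A$ is integral and has supersingular reduction at
$v_p$. The next estimate is uniform in $p$.

\begin{lemma}
\label{lem:count}
Let $a\in A$ and $t>0$. Let $\cX\subset\cJ(Y)$ have at least two
elements, and suppose $t_p(a,x)\ge t$ for all $x\in\cX$. Assume that
$t>1/(p-1)$ or that $p$ divides the conductor of no element of $\cX$.
Then $p\in\cS$ and
\begin{equation*}
\#\cX\le c_2Y^2p^{-\lceil t\rceil}.
\end{equation*}
In particular, $p\le c_2Y^2$.
\end{lemma}
\begin{proof}
We fix $x_0\in\cJ_1$ and let $H$ be the group of homomorphisms
$E_{x_0}\rightarrow E_a$ over $W_t$. It embeds in the group of
homomorphisms between the special fibers. It is an $\cO_K$-module, and
the degree is a positive definite quadratic form on it.

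For $x\in\cX$, Lemma \ref{lem:isogenies} provides an isogeny
$\eta_x:E_{x_0}\rightarrow E_x$ of degree at most $|d|^{1/2}Y$. We
choose an isomorphism $\theta_x:E_x\rightarrow E_a$ over $W_t$ and set
$u_x=\theta_x\eta_x\in H$. Suppose $u_x\beta=u_{x'}\beta'$ with
$\beta,\beta'\in\cO_K\ssm\{0\}$. Then
$\theta=\theta_{x'}^{-1}\theta_x$ satisfies
$\theta\eta_x\beta=\eta_{x'}\beta'$. On composing with the dual of
$\eta_x\beta$ we see that a multiple of $\theta$ lifts, so $x=x'$ by
Lemma \ref{lem:lift}. Thus the $u_x$ are pairwise linearly independent
over $K$. It follows that $H$ has rank $4$ over $\IZ$, and so
$p\in\cS$.

Let $u,w\in H$ be independent over $K$ and let $\hat u$ be the dual of
$u$. The endomorphism $\gamma=\hat uw$ is not in $K$, because
$u\gamma=(\deg u)w$. A quadratic subfield of a quaternion algebra is
its own centralizer, so $\kappa=\gamma\sqrt d-\sqrt d\gamma$ is not
zero. The Lie algebra of $E_{x_0}$ over $W_t$ is free of rank one.
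Hence the commutator $\kappa$ acts on it as zero, and so does the
positive integer $\hat\kappa\kappa=\deg\kappa$. This means
$v_p(\deg\kappa)\ge t$, and we obtain
\begin{equation}
\label{eq:commutator}
p^{\lceil t\rceil}\le\deg\kappa\le 4|d|(\deg u)(\deg w).
\end{equation}

Let $\lambda_1\le\cdots\le\lambda_4$ be the successive minima of $H$
for the norm $\deg^{1/2}$. Three vectors that are independent over
$\IZ$ do not lie on one $K$-line. So (\ref{eq:commutator}) gives
$(\lambda_1\lambda_3)^2\ge p^{\lceil t\rceil}/(4|d|)$. For distinct
$x,x'\in\cX$ the vectors $u_x,u_x\sqrt d,u_{x'},u_{x'}\sqrt d$ are
independent over $\IZ$, whence $\lambda_4\le R$ with
$R^2=|d|^{3/2}Y$. The number of elements of $H$ of norm at most $R$ is
bounded by an absolute constant times
\begin{equation*}
\prod_{i=1}^4\left(1+\frac R{\lambda_i}\right)
\le\frac{16R^4}{(\lambda_1\lambda_3)^2}
\le 64|d|^4Y^2p^{-\lceil t\rceil}.
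\end{equation*}
The $u_x$ are distinct and are among these elements.
\end{proof}

We also need that $\cS$ is sparse. The usual density statement for
supersingular primes of a number field ignores primes of higher
degree, so we include a proof.

\begin{lemma}
\label{lem:sparse}
The set $\cS$ has density zero among the primes.
\end{lemma}
\begin{proof}
Let $L/\IQ$ be a Galois extension of degree $e$ over which
$E=E_\alpha$ is defined. The rational $2$-adic Tate module of the Weil
restriction of $E$ to $\IQ$ is
$V=\bigoplus_{\sigma\in\Gal(L/\IQ)}V_2(\sigma E)$. Let $\Gamma$ be the
image of $\Gal(\IQbar/\IQ)$ in ${\rm GL}(V)$ and let $G$ be its
Zariski closure. Each $g\in G$ permutes the summands and $g^e$
preserves them. Let $Z\subset G$ consist of those $g$ for which
$g^{24e}$ is a scalar on at least one summand. This set is Zariski
closed and stable under conjugation. The $24$th power of the Frobenius
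endomorphism of a supersingular curve is an integer. So $Z$ contains
the Frobenius elements of all but finitely many $p\in\cS$.

By Serre's Open Image Theorem \cite{Serre}, the identity component
$G^0$ maps onto ${\rm GL}(V_2(\sigma E))$ for every $\sigma$. Thus $V$
is a semisimple representation of $G^0$, and $G^0$ is reductive. We
work over $\overline{\IQ}_2$ and fix a Borel subgroup of $G^0$ and a
maximal torus in it. Each component of $G$ contains an element $g$
that normalizes both. Then $g$ commutes with the cocharacter $\mu$
given by the sum of the positive coroots. As $\mu$ has two distinct
weights on each summand, the element
$(g\mu(s))^{24e}=g^{24e}\mu(s)^{24e}$ is a scalar there for only
finitely many $s$. So $Z$ contains no component of $G$.

A non-empty open subset of $\Gamma$ is Zariski dense in some component
of $G$. Hence $Z\cap\Gamma$ is an analytic subset of $\Gamma$ with
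empty interior, and it has Haar measure zero. The lemma follows from
Chebotarev's Density Theorem.
\end{proof}

By a congruence we mean a triple $(p,a,x)$ with $a\in A$,
$x\in\cJ(Y)$, and $t_p(a,x)>0$. Its weight is $t_p(a,x)\log p$ and its
conductor is that of $x$. We call it \emph{isolated} if $p>Y$ and
\begin{equation*}
t_p(a,x)>t_p(a,x')\quad\text{for all}\quad x'\in\cJ(Y)\ssm\{x\}.
\end{equation*}
We call it \emph{good} if it is isolated and if $\tau a$ is isogenous
to $a$ for all $\tau\in D_p$. These notions depend on $Y$. The next
two lemmas bound the weight of the congruences that are not good as
$Y\rightarrow\infty$.

\begin{lemma}
\label{lem:nonisolated}
There is a set $\cE(Y)$ of $o(Y)$ integers such that the congruences
that are not isolated and whose conductor is not in $\cE(Y)$ have
total weight $o(Y^2\log Y)$.
\end{lemma}
\begin{proof}
We fix $p$ and $a$ and divide $\cJ(Y)$ into two classes. The first
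consists of the elements whose conductor is prime to $p$, and here we
set $\delta=0$. The second consists of the others, and here we set
$\delta=1/(p-1)$. In each non-empty class we choose an element $x^*$
that maximizes $t_p(a,\cdot)$.

For $t>\delta$ we apply Lemma \ref{lem:count} to the set of $x$ in the
class with $t_p(a,x)\ge t$. If this set contains some $x\not=x^*$,
then it also contains $x^*$. Integrating over $t$ gives
\begin{equation}
\label{eq:integrated}
\sum_{x\not=x^*}\max\{0,t_p(a,x)-\delta\}
\le c_2Y^2\sum_{k\ge1}p^{-k}\le\frac{2c_2Y^2}{p},
\end{equation}
where $x$ runs over the class. The left side vanishes unless $p\in\cS$
and $p\le c_2Y^2$.

Let $\cE(Y)$ consist of the conductors of all $x^*$ that were chosen
for some $p\le Y$ and $a\in A$. Then $\#\cE(Y)=O(Y/\log Y)$. If $p>Y$,
then the first class is all of $\cJ(Y)$. In this case, a congruence
$(p,a,x^*)$ that is not isolated has the same weight as some $(p,a,x)$
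with $x\not=x^*$. We account for it by doubling
(\ref{eq:integrated}). So the total weight in question is at most
$\#A$ times
\begin{equation*}
4c_2Y^2\sum_{\substack{p\in\cS\\ p\le c_2Y^2}}\frac{\log p}p
+\sum_{f\le Y}h_f\sum_{p\mid f}\frac{\log p}{p-1}.
\end{equation*}
The first term is $o(Y^2\log Y)$ by Lemma \ref{lem:sparse} and partial
summation. In the second term the inner sum is $O(\log\log Y)$. So
this term is $O(Y^2(\log\log Y)^2)$ by (\ref{eq:hf}).
\end{proof}

\begin{lemma}
\label{lem:gcd}
The isolated congruences that are not good have total weight
\begin{equation*}
O\bigl(Y^2(\log Y)^{1/2}\log\log Y\bigr).
\end{equation*}
\end{lemma}
\begin{proof}
Let $(p,a,x)$ be such a congruence. We choose $\tau\in D_p$ such that
$b=\tau a$ is not isogenous to $a$. The singular moduli $x$ and
$\tau x$ have the same conductor. By Lemma \ref{lem:isogenies}(ii) we
have $\Phi_n(x,\tau x)=0$ for some $n$ in
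\begin{equation*}
\mathcal N=\{n\le|d|^{1/2}Y;\,\, n\text{ is the norm of a non-zero
ideal of }\cO_K\}.
\end{equation*}
The four numbers $a,b,x,\tau x$ are integral at $v_p$, and
$v_p(b-\tau x)=v_p(a-x)\ge t_p(a,x)$. Hence
$v_p(\Phi_n(a,b))\ge t_p(a,x)$.

A pair $(p,a)$ belongs to at most one isolated congruence. So the
total weight is at most
\begin{equation*}
\sum_{a,b}\ \sum_{n\in\mathcal N}\ \sum_p
\max\{0,v_p(\Phi_n(a,b))\}\log p
\le c_1(\#A)^2\sum_{n\in\mathcal N}\psi(n)\log 2n,
\end{equation*}
where $(a,b)$ runs over the non-isogenous pairs in $A$ and where we
used (\ref{eq:Phi}). Every element of $\mathcal N$ is represented by
one of the finitely many reduced binary quadratic forms of
discriminant $d$. The theorem of Landau and Bernays \cite{Bernays}
thus gives $\#\mathcal N=O(Y/(\log Y)^{1/2})$. Each term of the last
sum is $O(Y\log Y\log\log Y)$, and the lemma follows.
\end{proof}

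\section{Proof of Theorem \ref{thm:degone}}
\label{sec:degone}

We abbreviate $\log^+s=\log\max\{1,s\}$. The following lemma contains
what we need from \cite{Habegger}.

\begin{lemma}
\label{lem:habegger}
We have $h(x)\ge c_3\log f-c_4$ for all $x\in\cJ_f$. Moreover, as
$f\rightarrow\infty$,
\begin{equation}
\label{eq:arch}
\frac1{h_f}\sum_{a\in A}\sum_{x\in\cJ_f}\log^+|a-x|^{-1}=o(\log f).
\end{equation}
\end{lemma}
\begin{proof}
The first claim follows from Lemma 1 \cite{Habegger}, which rests on
work of Colmez and of Nakkajima and Taguchi. Section 3 of the same
paper deduces from David and Hirata-Kohno's estimate \cite{DHK} that
$\log|a-x|\ge-c_5\log(|d|f^2)$ for all $a\in A$ and $x\in\cJ_f$.

Let $\epsilon\in(0,1)$. By the theorem of Duke \cite{Duke} and
Clozel--Ullmo \cite{CU}, the sets $\cJ_f$ equidistribute with respect
to the hyperbolic probability measure on the $j$-line. So the
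proportion of $x\in\cJ_f$ with $|a-x|<\epsilon$ tends to the measure
of this disc. These $x$ contribute at most $c_5\log(|d|f^2)$ each, and
the others contribute at most $|\log\epsilon|$ each. We divide by
$\log f$, let $f\rightarrow\infty$, and then let
$\epsilon\rightarrow0$.
\end{proof}

Next we choose the level structure. If $a,b\in A$ are isogenous, then
${\rm Hom}(E_a,E_b)$ is infinite cyclic. Its generators are the only
cyclic isogenies, and we write $n(a,b)$ for their degree. Let $M$ be
the maximum of all $n(a,b)$, and let $N$ be the product of the primes
that divide at least one of them. If $\alpha$ is isogenous to none of
its other conjugates, then $M=N=1$.

\begin{lemma}
\label{lem:direction}
There is a cyclic subgroup $C\subset E_\alpha$ of order $N$ with the
following property. If $b\in A$ is isogenous to $\alpha$ and $\ell$ is
a prime divisor of $n(\alpha,b)$, then the kernel of the cyclic
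isogeny $E_\alpha\rightarrow E_b$ contains $C[\ell]$.
\end{lemma}
\begin{proof}
Let $\ell\mid N$, and let $\ell^k$ be the largest power of $\ell$ that
divides some $n(a,b)$. The Galois group acts transitively on $A$ and
preserves $n(\cdot,\cdot)$. So there are $b\in A$ and a cyclic isogeny
$\eta:E_\alpha\rightarrow E_b$ whose degree is divisible by $\ell^k$.
Let $C_\ell$ be the subgroup of order $\ell$ in its kernel. The dual
$\hat\eta$ is cyclic too, so $\hat\eta(E_b[\ell])=C_\ell$.

Suppose that $b'\in A$ and that $\eta':E_\alpha\rightarrow E_{b'}$ is
cyclic of degree divisible by $\ell$. If $\eta'(C_\ell)\not=0$, then
the isogeny $\eta'\hat\eta$ is not divisible by $\ell$. But its degree
is divisible by $\ell^{k+1}$, so $\ell^{k+1}\mid n(b,b')$. This
contradicts the choice of $k$. Hence we may take for $C$ the sum of
the $C_\ell$.
\end{proof}

The pair $(E_\alpha,C)$ defines a point $P\in X_0(N)(\IQbar)$. The
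curve $X_0(N)$ has a smooth and proper model over $\IZ[1/N]$, and
reductions of points refer to this model. The next lemma adapts the
device used in Section 3 \cite{Habegger}.

\begin{lemma}
\label{lem:level}
There is a constant $p_0\ge N$ with the following property. Let
$Q\in X_0(N)(\IQbar)$ lie above a singular modulus $x$. If $L/\IQ$ is
a sufficiently large finite Galois extension, then
\begin{equation*}
h(x)\le c_6+\frac{c_7}{[L:\IQ]}\sum_{\sigma\in\Gal(L/\IQ)}
\Bigl(\log^+|\sigma(\alpha-x)|^{-1}
+{\sum_p}'\,t_p(\sigma\alpha,\sigma x)\log p\Bigr).
\end{equation*}
The inner sum runs over all $p\le p_0$ and over those $p>p_0$ for
which $\sigma P$ and $\sigma Q$ have the same reduction at $v_p$.
\end{lemma}
\begin{proof}
By the Riemann--Roch Theorem there is a non-constant function $g$ on
$X_0(N)$, defined over a number field, whose only pole is $P$. Note
that $Q\not=P$. The heights attached to two non-constant functions on
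a curve are comparable, so $h(x)=O(1+h(g(Q)))$.

The function $g$ is regular outside the fiber of $j$ above $\alpha$.
So it is integral over $\IQbar[1/(j-\alpha)]$. Let $|\cdot|_v$ be the
complex absolute value or one of the $p^{-v_p(\cdot)}$. An equation of
integral dependence gives
\begin{equation*}
\log^+|\sigma(g(Q))|_v\le c_8\log^+|\sigma(\alpha-x)|_v^{-1}+b_v,
\end{equation*}
where $b_v$ is independent of $Q$ and $\sigma$ and vanishes for all
but finitely many $v$.

If $p_0$ is large and $p>p_0$, then each of the finitely many
conjugates $\sigma g$ is regular on the complement of the section
$\sigma P$ in the model at $v_p$. So the left side vanishes unless
$\sigma P$ and $\sigma Q$ have the same reduction. To obtain
$h(g(Q))$ we sum over $v$ and average over $\sigma$. The lemma now
follows from (\ref{eq:GZ}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degone}]
Let $X$ be large and set $Y=MX$. We must verify the conclusion for all
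but $o(X)$ integers $f\le X$. We may assume that $Y\ge p_0$ and that
$v_p(a)=v_p(a-1728)=0$ for all $a\in A$ and all $p>Y$.

Let $B(f)$ be the total weight of the congruences of conductor $f$
that are not good. We claim that
\begin{equation}
\label{eq:Bsmall}
B(f)\le\frac{c_3}{2c_7}h_f\log f
\end{equation}
for all but $o(X)$ integers $f\le X$. Indeed, by Lemmas
\ref{lem:nonisolated} and \ref{lem:gcd} the sum of $B(f)$ over all
$f\le X$ outside $\cE(Y)$ is $o(X^2\log X)$. Fix $\epsilon\in(0,1)$.
The function $f/\varphi(f)$ has bounded mean, so
$\varphi(f)\ge\epsilon^2X$ for all but $O(\epsilon X)$ integers
$f\le X$. For these, $h_f\log f\ge\epsilon^2X\log(\epsilon^2X)/3$ by
(\ref{eq:hf}). So only $o(X)$ of them violate (\ref{eq:Bsmall}). As
$\epsilon$ was arbitrary, our claim follows.

Now let $f\in[X^{1/2},X]$ satisfy (\ref{eq:Bsmall}) and let
$x\in\cJ_f$. For each prime $\ell\mid N$ we choose a descending
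subgroup of $E_x$ of order $\ell$. Their sum defines a point
$Q\in X_0(N)(\IQbar)$ above $x$, and we apply Lemma \ref{lem:level} to
it.

Suppose that none of the congruences $(p,\sigma\alpha,\sigma x)$ that
appear in this lemma is good. Since $x$ has degree $h_f$, each pair in
$A\times\cJ_f$ equals $(\sigma\alpha,\sigma x)$ for at most
$[L:\IQ]/h_f$ elements $\sigma$. Then Lemma \ref{lem:habegger} and
(\ref{eq:Bsmall}) yield
\begin{equation*}
c_3\log f-c_4\le h(x)\le c_6+o(\log f)+c_7\frac{B(f)}{h_f}
\le\Bigl(\frac{c_3}2+o(1)\Bigr)\log f,
\end{equation*}
which is false for large $X$.

So there are $\sigma$ and $p>Y$ such that, with $a=\sigma\alpha$ and
$y=\sigma x$, the congruence $(p,a,y)$ is good and the points
$\sigma P=(E_a,C_a)$ and $\sigma Q=(E_y,C_y)$ have the same reduction.
By conjugation, $C_a$ has the property in Lemma \ref{lem:direction}
with $a$ in place of $\alpha$, and the subgroups of prime order of
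$C_y$ are descending. We set $t=t_p(a,y)$ and fix an isomorphism
$\theta:E_a\rightarrow E_y$ over $W_t$. Some isomorphism between the
special fibers takes $C_a$ to $C_y$. So does $\theta$, as the only
automorphisms are $\pm1$.

We will show that any $\tau\in D_p$ fixes $a$ and $y$. Equality holds
on the left of (\ref{eq:GZ}), and $\tau$ preserves $v_p$ and permutes
$\cJ(Y)$. So $(p,\tau a,\tau y)$ is isolated and
$t_p(\tau a,\tau y)=t$. As $(p,a,y)$ is good, there is a cyclic
isogeny $\eta:E_a\rightarrow E_{\tau a}$. Its degree $n$ satisfies
$n\le M<p$.

Assume $n>1$. The kernel of $\eta$ is \'etale, so $\theta(\ker\eta)$
lifts to a cyclic subgroup $C'\subset E_y$ of order $n$. For each
prime $\ell\mid n$, Lemma \ref{lem:direction} shows that
$C'[\ell]=C_y[\ell]$, and this subgroup is descending. By Lemma
\ref{lem:isogenies}(iii) the singular modulus $y'=j(E_y/C')$ has
conductor $nf\le Y$. In particular, $y'\in\cJ(Y)\ssm\{\tau y\}$. But
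$\theta$ induces an isomorphism $E_{\tau a}\rightarrow E_y/C'$ over
$W_t$, so $t_p(\tau a,y')\ge t$. This is impossible since
$(p,\tau a,\tau y)$ is isolated.

Hence $n=1$ and $\tau a=a$. Then $t_p(a,\tau y)=t$, and so $\tau y=y$
because $(p,a,y)$ is isolated. We conclude that the completion of
$\IQ(a,y)$ at $v_p$ is $\IQ_p$. As $v_p(a-y)>0$ and $p>Y\ge f$, the
prime of $\IQ(\alpha,x)$ defined by $v_p\circ\sigma$ has the desired
properties.
\end{proof}

\section{Proof of Theorems \ref{thm:LT} and \ref{thm:orders}}

The singular modulus $j(\cO_f)$ is real. Genus theory and real
singular moduli are also central to Elkies's argument \cite{Elkies1}.
He uses them to produce supersingular primes, whereas we use them to
exclude such primes.

\begin{lemma}
\label{lem:genus}
Let $x=j(\cO_f)$ and let $p\nmid f$ be inert in $K$. If $\IQ(x)$ has a
prime of degree one above $p$, then $-p$ is a square modulo $f$.
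\end{lemma}
\begin{proof}
It suffices to show $\chi(-p)=1$ for every quadratic Dirichlet
character $\chi$ modulo $f$. Let $k$ be the quadratic field attached
to $\chi$. The ring class field $K(x)$ is Galois over $\IQ$. With
finitely many exceptions, a prime that splits completely in it is the
norm of an element of $\IZ+f\cO_K$, see Section 9 \cite{Cox}. Such a
prime is a square modulo $f$, so it splits in $k$. Chebotarev's
Density Theorem implies $k\subset K(x)$.

We have $K(x)\cap\IR=\IQ(x)$. So $p$ splits in every real quadratic
subfield of $K(x)$. If $k$ is real, this gives $\chi(p)=1=\chi(-1)$.
If $k$ is imaginary, then $p$ splits completely in $kK\cap\IR$ and is
inert in $K$. So it is inert in $k$, and $\chi(p)=-1=\chi(-1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orders}]
We apply Theorem \ref{thm:degone} to $\alpha=j(E)$. Let $f$ be a large
multiple of $m$ outside the exceptional set and let $x=j(\cO_f)$. We
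obtain a prime of $\IQ(\alpha,x)$ of degree one and residue
characteristic $p>f$ at which $\alpha\equiv x$. The prime
$\mathfrak p$ of $F$ below it has degree one too. As $p$ is large, it
is unramified in $K$ and $E$ has good reduction at $\mathfrak p$.

If $p$ were inert in $K$, then $\mathfrak p$ would be supersingular
and $-p$ would be a square modulo $m$ by Lemma \ref{lem:genus}. The
hypothesis excludes this for large $f$. So $p$ splits in $K$. By
Deuring's Theorem, Theorem 12, Chapter 13 \cite{Lang}, the reduction
of $E$ at $\mathfrak p$ is ordinary with endomorphism ring $\cO_f$.
This is the first claim.

We now bound $p$. For a suitable $\sigma\in\Gal(\IQbar/\IQ)$ we have
$v_p(\sigma\alpha-\sigma x)\ge1$. By Lemma \ref{lem:isogenies}(i)
there is $x_1\in\cJ_1$ with $\Phi_f(x_1,\sigma x)=0$, and then
$v_p(\Phi_f(x_1,\sigma\alpha))\ge1$. Thus (\ref{eq:Phi}) gives
\begin{equation*}
\log p\le c_1\psi(f)\log 2f.
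\end{equation*}
The function $\psi(f)/f$ has bounded mean. So there is $c_9$,
depending on $m$, such that for large $Z$ at least $Z/(2m)$ of the
integers $f\le Z$ considered above satisfy $\psi(f)\le c_9f$.
Different $f$ lead to different $\mathfrak p$, since the endomorphism
rings differ. Hence
\begin{equation*}
\pi_{E,K}\bigl(\exp(c_1c_9Z\log 2Z)\bigr)\ge\frac Z{2m}
\end{equation*}
for all large $Z$, and this implies (\ref{eq:LT}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LT}]
We take a model of $E'$ over $F'=\IQ(j(E'))$. Say $F'$ contains the
imaginary quadratic field of discriminant $-m$, and let $\chi$ be its
character. If $F'$ has a prime of degree one above $p$, then
$\chi(p)=1$. So $\chi(-p)=-1$, and $-p$ is not a square modulo $m$.
The hypothesis of Theorem \ref{thm:orders} therefore holds for $E'$,
and we obtain (\ref{eq:LT}) for this curve.

Let $F$ be the field of definition of $E$. The two curves become
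isogenous over a number field containing $F$ and $F'$. At all but
finitely many of its primes, both have good reduction and the
reductions have the same geometric endomorphism algebra. A prime of
$F$ above $p$ has norm at most $p^{[F:\IQ]}$. Hence
\begin{equation*}
\pi_{E,K}\bigl(X^{[F:\IQ]}\bigr)\ge\frac{\pi_{E',K}(X)}{[F':\IQ]}-O(1),
\end{equation*}
and (\ref{eq:LT}) follows for $E$.
\end{proof}

\begin{proof}[Proof of the corollary]
Suppose first that $E$ has a rational point of order $2$ and negative
discriminant. The other two points of order $2$ are defined over an
imaginary quadratic field and are conjugate over $\IQ$. So the same
holds for the $j$-invariants of the quotients by these points. The two
quotients are not isomorphic, as $E$ has no complex multiplication.
Thus either $j$-invariant generates the imaginary quadratic field, and
Theorem \ref{thm:LT} applies.

If all points of order $2$ are rational, then $E$ has an equation
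$y^2=x(x-r)(x-s)$ with rational $r<0<s$. Its quotient by $(0,0)$ is
\begin{equation*}
y^2=x\bigl(x^2+2(r+s)x+(r-s)^2\bigr).
\end{equation*}
The quadratic factor has discriminant $16rs<0$. So this curve is as in
the first case, and Theorem \ref{thm:LT} applies to $E$ as well.
\end{proof}

\end{document}
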